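\documentclass[11pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\leg}{\Lambda}
\newcommand{\dfn}[1]{\textbf{#1}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Four Cusps on Every Caustic of a Convex Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $k$, the $k$-th conjugate locus of a point on a closed convex surface has at least four cusps. This is classical for $k=1$. For higher $k$, Arnold proved it for surfaces close to a round sphere and asked about the general case. Our result holds on every Riemannian or Finsler sphere on which the locus is defined. We deduce it from a graded four-cusp theorem for Legendrian isotopies of fronts on the sphere, whose proof rests on a mod $2$ linking property of the canonical ruling of a front that is filled by a Lagrangian disk.
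\end{abstract}


\maketitle

\section{Introduction}
\label{sec:intro}

This paper addresses a question that goes back to Jacobi and Arnold: how many cusps must a caustic on a convex surface have? Let $p$ be a point on a closed surface of positive curvature in $\rr^3$. For a unit vector $\theta$ at $p$, let $t_k(\theta)$ be the distance from $p$ to the $k$-th conjugate point along the geodesic with initial velocity $\theta$. The \dfn{$k$-th caustic} of $p$ is the closed curve $\theta \mapsto \exp_p(t_k(\theta)\theta)$. Its velocity is $t_k'(\theta)$ times that of the geodesic, so its \dfn{cusps}, by which we mean its singular points, correspond to the critical points of $t_k$.

The first caustic is well understood. Jacobi \cite{jacobi} observed that it must have cusps and asserted that it has four on an ellipsoid, an assertion proved by Itoh and Kiyohara \cite{ik}. On an arbitrary convex surface it has at least four, by a theorem that Blaschke \cite{blaschke} attributes to Carath\'eodory; see \cite{waters} for a modern treatment. One can find these cusps by looking at the ends of the cut locus.

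The higher caustics are harder to reach, since the geodesics that produce them have long ceased to minimize. Arnold used the Sturm--Hurwitz theorem to find four cusps on the $k$-th caustic of a generic perturbation of the round sphere, where the allowed size of the perturbation depends on $k$, and he asked whether the cusps survive on every convex surface; see \cite{arnold:book, arnold:caustiques, arnold:waves}. Bor and Tabachnikov \cite{bt} proved the analogous statement for caustics by reflection in a convex planar billiard. Two neighboring conjectures of Arnold have also been settled: Chekanov and Pushkar \cite{cp} showed that four cusps must appear when a front is turned inside out in the plane, and Guillermou \cite{g:cusps} proved the three cusps conjecture. As far as we know, the question about convex surfaces has remained open for every $k \geq 2$.

We answer it affirmatively. Convexity is needed only to guarantee that the conjugate points exist.

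\begin{thm}
\label{thm:caustic}
Equip $S^2$ with a smooth Riemannian or Finsler metric, and let $k \geq 1$. If every geodesic leaving a point $p$ has a $k$-th conjugate point, then the $k$-th caustic of $p$ has at least four cusps. If it has only finitely many, then $t_k$ has at least two local minima and two local maxima.
\end{thm}

Finsler metrics are assumed to be strongly convex, but they need not be reversible. At a strict local extremum of $t_k$ the caustic reverses direction, so the last sentence of the theorem provides four cusps in the visual sense.

Theorem~\ref{thm:caustic} is a consequence of a statement in contact topology. The wave fronts issuing from $p$ lift to an isotopy of Legendrian knots in the space of cooriented contact elements of $S^2$. Each knot carries a real-valued \dfn{grading} $\gamma$, and the $k$-th caustic is swept out by the points at which $\gamma = k\pi$. We call a graded Legendrian knot \dfn{standard} if it is isotopic, as a graded knot, to a fiber with grading $0$. Since the grading of a standard knot may be shifted by any multiple of $\pi$, it suffices to study the zeros of $\gamma$.

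\begin{thm}
\label{thm:eversion}
Let $(\leg_t,\gamma_t)$, $t \in [0,1]$, be an isotopy of standard graded Legendrian knots. If $\gamma_0<0$ and $\gamma_1>0$, then some $\gamma_t$ has at least four zeros, counted with multiplicity.
\end{thm}

This goes beyond the four-cusp theorem of \cite{cp} in two ways, and the application needs both. The fronts may sweep across the whole sphere, and the four cusps all have the \emph{same prescribed} grading. A count of all the cusps of a wave front would not suffice, as a single front may have cusps on many different caustics.

The same theorem applies to waves that start from a curve.

\begin{cor}
\label{cor:focal}
\leavevmode
\begin{enumerate}
\item Theorem~\ref{thm:caustic} remains true if $p$ is replaced by a cooriented simple closed curve and conjugate points are replaced by focal points along its normal geodesics.
\item A cooriented closed immersed curve on the round sphere whose Legendrian lift is Legendrian isotopic to a fiber has at least four vertices.
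\end{enumerate}
\end{cor}

Our strategy has a parallel in the study of Lagrangian fillings by Chen, Crider-Phillips, Reinoso, Sabloff, and Yao \cite{ccrsy}. Building on work of Atiponrat \cite{atiponrat}, they show that the canonical ruling induced by a decomposable filling remembers the topology of that filling, and they turn this fact into an obstruction by taking a mod $2$ linking number. A standard knot is filled by a Lagrangian disk, so each arc of its canonical ruling ought to cut the filling in two. We prove an algebraic form of this expectation in Proposition~\ref{prop:separate}, and the resulting linking number, computed in Theorem~\ref{thm:link}, forces the grading to change sign four times.

The rulings of \cite{ccrsy} are defined for fronts in the plane without vertical tangents, whereas ours are defined on the sphere. Several of our tools are borrowed. Carrying a ruling through an eversion in order to detect cusps is the idea of Chekanov and Pushkar \cite{cp}. Reading a ruling from a sheaf is due to Shende, Treumann, and Zaslow \cite{stz}. Decomposing a sheaf along circles in $S^2$ and following the microlocal values of its endomorphisms is Guillermou's technique \cite{g:cusps}. Our radius function is a minimax selector in the sense of Viterbo \cite{viterbo}. What we add are the linking theorem and the antipodal argument that exploits it.

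We begin in Section~\ref{sec:background} with gradings and sheaves. Section~\ref{sec:obstruct} constructs the canonical ruling and derives the obstruction. We prove Theorem~\ref{thm:eversion} in Section~\ref{sec:eversion}, and we return to geodesics in Section~\ref{sec:caustics} to prove Theorem~\ref{thm:caustic} and Corollary~\ref{cor:focal}.

\section{Background on Fronts and Sheaves}
\label{sec:background}

This section fixes conventions for graded Legendrian knots and states the facts from microlocal sheaf theory that we use. General references for the latter are \cite{g:book, ks}. Nothing here is new.

\subsection{Graded Legendrian Knots}
\label{ssec:graded}

Let $S^2 \subset \rr^3$ be the unit sphere. Until Section~\ref{sec:caustics}, distances refer to the round metric. We write $D(x,\rho)$ and $B(x,\rho)$ for the closed and open disks with center $x$ and radius $\rho$.

The space $Y$ of cooriented contact elements consists of the pairs $(q,\nu)$ of orthogonal unit vectors, and it has the contact form $\langle \nu, dq\rangle$. The \dfn{front} of a Legendrian knot $\leg \subset Y$ is its image under $(q,\nu) \mapsto q$, cooriented by $\nu$. A front is \dfn{generic} if its only singularities are finitely many semicubical cusps and transverse double points.

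If $(q(\theta),\nu(\theta))$ parametrizes $\leg$ and $n = q \times \nu$, then $q' = an$ and $\nu' = bn$ for functions $a$ and $b$ with no common zero.

\begin{defn}
A \dfn{grading} of $\leg$ is a smooth function $\gamma \colon \leg \to \rr$ such that $(a,b)$ is everywhere proportional to $(\sin\gamma,\cos\gamma)$. At a point where $\gamma \notin \pi\zz$, the \dfn{Maslov potential} is $\mu = \lfloor \gamma/\pi \rfloor$.
\end{defn}

Thus, $\gamma$ is a lift to $\rr$ of the spherical radius of curvature of the front, and the front fails to be immersed exactly where $\gamma \in \pi\zz$. A grading extends uniquely along any Legendrian isotopy, and any Legendrian isotopy extends to a contact isotopy of $Y$.

\begin{ex}
\label{ex:round}
The fiber $Y_x$ over a point $x$ has the grading $\gamma = 0$. The round geodesic flow
\[ R_s(q,\nu) = (q\cos s + \nu \sin s,\ -q \sin s + \nu\cos s) \]
is a contact isotopy, and it adds $s$ to every grading. For $0<\rho<\pi$, we set $K(x,\rho) = R_\rho(Y_x)$; its front is $\partial D(x,\rho)$, cooriented outward. The knot $K(-x,\pi-\rho)$ has the same front with the opposite coorientation.
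\end{ex}

As in the introduction, $(\leg,\gamma)$ is \dfn{standard} if it is graded isotopic to $(Y_x,0)$. The choice of $x$ does not matter.

\begin{lem}
\label{lem:standard}
\leavevmode
\begin{enumerate}
\item If $(\leg,\gamma)$ is standard, then so is $(\leg,\gamma+k\pi)$ for every $k \in \zz$.
\item Any two standard knots with negative gradings are joined by an isotopy through knots with negative gradings. The same holds for positive gradings.
\end{enumerate}
\end{lem}

\begin{proof}
The flow $R_s$ carries $(Y_x,0)$ to $(Y_{-x},\pi)$, and a path of rotations carries the latter to $(Y_x,\pi)$. This gives (1). For (2), join the two knots by any graded isotopy, and choose $N>0$ larger than all of the gradings that occur in it. Flow backward for time $N$, follow the image of the isotopy under $R_{-N}$, and then flow forward for time $N$. The positive case is symmetric.
\end{proof}

\subsection{Sheaves}
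\label{ssec:sheaves}

We work over $\ff = \zz/2\zz$, and a sheaf means an object of the bounded derived category of sheaves of $\ff$-vector spaces. We identify $(q,\nu) \in Y$ with the ray spanned by the covector $-\langle \nu,\cdot\rangle$ at $q$, and we write $\ms(F) \subset Y$ for the set of rays in the microsupport of a sheaf $F$ on $S^2$. The sign is chosen so that $\ms(\ff_{D(x,\rho)}) = K(x,\rho)$.

If $f$ is a function defined near $q$ whose differential at $q$ spans the ray $y$, then we call $(R\Gamma_{\{f \geq f(q)\}}F)_q$ a \dfn{microstalk} of $F$ at $y$. It vanishes if $y \notin \ms(F)$. We will need the following facts.

\begin{description}
\item[Propagation] If some point of $Y_q$ is not in $\ms(F)$, then there are compact sets $\Delta' \subset \Delta$ with $q \in \Delta \setminus \Delta'$ such that $H^*(\Delta;F) \to H^*(\Delta';F)$ is an isomorphism \cite[Proposition 5.1.1]{ks}.

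\item[Morse Theory] Let $f = \dist(x,\cdot)$ and $0<\rho<\pi$. The microstalk of $Rf_*F$ at $\rho$ in the direction $-d\rho$ is the cohomology of $R\Gamma_{\{f \leq \rho\}}F$ on the circle $f^{-1}(\rho)$, and only the points of $\ms(F) \cap K(x,\rho)$ contribute to it. The same holds for $+d\rho$, with $\{f \geq \rho\}$ and $K(-x,\pi-\rho)$. If $\ms(F)$ misses $K(x,\rho)$ for all $\rho \in [\rho_1,\rho_2]$, then restriction from $\{f>\rho_1\}$ to $\{f>\rho_2\}$ is an isomorphism on the cohomology of $F$ \cite[\S5.4]{ks}.

\item[Simple Sheaves] Suppose that $\ms(F)$ is a Legendrian knot $\leg$ and that $F$ is simple along $\leg$. If a level set of $f$ has a nondegenerate tangency with an immersed branch of the front at $y \in \leg$, and $df$ spans the ray $y$, then the microstalk defined by $f$ is one-dimensional. Further, $\mu hom(F,F)$ is the constant sheaf of rank one along $\leg$. Hence an endomorphism $g$ of $F$ over an open set $W$ acts on all microstalks at $y$ by one scalar $g(y) \in \ff$, and $g(y)$ is locally constant on the part of $\leg$ over $W$. See \cite[Theorem 6.1.2 and \S7.5]{ks} and \cite{g:cusps}.
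\end{description}

Contact isotopies act on sheaves by a theorem of Guillermou, Kashiwara, and Schapira.

\begin{thm}[{\cite[Theorem 3.7 and Proposition 3.12]{gks}}]
\label{thm:gks}
Let $\Phi_t$, $t \in [0,1]$, be a contact isotopy of $Y$ that starts at the identity. Every sheaf $F$ on $S^2 \times \{0\}$ extends uniquely to a sheaf on $S^2 \times [0,1]$ whose microsupport, away from the zero section, lies in the trace of $\ms(F)$ under the isotopy. Restriction to time $t$ defines an autoequivalence $\mathcal{K}_t$ of the category of sheaves on $S^2$, and $\ms(\mathcal{K}_tF) = \Phi_t(\ms(F))$.
\end{thm}

By uniqueness, the reversed isotopy induces the inverse equivalence, and $\mathcal{K}_t$ fixes the constant sheaf $\ff_{S^2}$. The functors $\mathcal{K}_t$ also preserve simplicity; see \cite{g:book}. For the round flow, we have
\begin{equation}
\label{eq:round}
\mathcal{K}_s \ff_{D(x,\rho)} = \ff_{D(x,\rho+s)}
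\qquad \text{and} \qquad
\mathcal{K}_{-\rho}\, \ff_{\{x\}} = \ff_{B(x,\rho)}[2],
\end{equation}
the first when $\rho$ and $\rho+s$ lie in $[0,\pi)$ and the second when $0<\rho<\pi$ \cite[Examples 3.10 and 3.11]{gks}.

We say that $(\leg,\gamma,F)$ is a \dfn{standard triple} if it is obtained from $(Y_x,0,\ff_{\{x\}})$ by finitely many contact isotopies. The skyscraper $\ff_{\{x\}}$ represents the cotangent fiber at $x$, so $F$ represents a Lagrangian disk that fills $\leg$.

\begin{prop}
\label{prop:triple}
A standard triple $(\leg,\gamma,F)$ has the following properties.
\begin{enumerate}
\item We have $\ms(F) = \leg$, and $F$ is simple along $\leg$.
\item The cohomology $H^*(S^2;F)$ is one-dimensional and lies in degree $0$, and $\Ext^1(F,F)=0$.
\item Suppose that $y$ is the only point of $\leg$ over $q$ and that $\gamma(y) \notin \pi\zz$. Near $q$, let $H$ be the closed side of the front out of which the coorientation points, and let $H^c$ be its complement. Then $F$ is locally the direct sum of a constant complex and one of
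\[ \ff_H[-\mu(y)] \qquad \text{or} \qquad \ff_{H^c}[1-\mu(y)]. \]
\item If the front is generic, then $F$ is locally constant on the strata that the front defines, and its stalks are finite-dimensional.
\end{enumerate}
\end{prop}

\begin{proof}
The first two properties hold for $\ff_{\{x\}}$ and are preserved by $\mathcal{K}_t$.

In (3), the sheaf is locally pulled back from an interval transverse to the front \cite[Proposition 5.4.5]{ks}. On that interval it is a sum of constant sheaves and sheaves supported on half-lines, and simplicity leaves exactly one of the latter. This gives the stated form with some integer $\mu_F(y)$ in place of $\mu(y)$. The degree of a simple sheaf changes along a path by the Maslov index of the path \cite[\S7.5]{ks}. Applied to the sheaves on $S^2 \times [0,1]$, this shows that $\mu_F$ agrees with $\lfloor \gamma/\pi\rfloor$ up to a universal sign and additive constant. Both are fixed by \eqref{eq:round}, in which $(\gamma,\mu_F)$ takes the values $(\rho,0)$ and $(-\rho,-1)$.

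For (4), local constancy follows from \cite[Proposition 8.4.1]{ks}, since a generic front is locally diffeomorphic to a semialgebraic set. By Sard's theorem, almost every point of $S^2$ is crossed only finitely many times during the isotopies, each time transversely by an immersed branch. Each crossing changes the dimension of the stalk by one. The stalks off the front are therefore finite-dimensional, and the local models along the front \cite{stz} give the same for the remaining stalks.
\end{proof}

\section{An Obstruction from Canonical Rulings}
\label{sec:obstruct}

Fix a standard triple $(\leg,\gamma,F)$. We first use $F$ to pair up the points of $\leg$ that lie over a circle, and we show that each pair behaves like the boundary of a separating arc. We next single out two points of $\leg$ at which the front touches circles with a given center. The obstruction arises from the linking between these two points and the pairs.

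\subsection{The Canonical Ruling along a Circle}
\label{ssec:ruling}

Assume that the front of $\leg$ is generic. A round circle $C \subset S^2$ is \dfn{admissible} if it is transverse to the front and avoids the cusps and double points.

A \dfn{string} of degree $j$ on $C$ is the pushforward of $\ff_I[-j]$ under the universal covering $\rr \to C$, where $I$ is a bounded interval. Every constructible sheaf on a circle is a finite direct sum of strings and shifted local systems, and the strings are unique up to isomorphism and reordering. Likewise, every compactly supported constructible sheaf on $\rr$ is a finite direct sum of sheaves $\ff_I[-j]$. These statements are forms of the classification of representations of quivers of types $\tilde{A}$ and $A$; see \cite{g:cusps}.

Choose such a decomposition of $F|_C$. By Proposition~\ref{prop:triple}(3), exactly one end of exactly one string lies at each point where $C$ meets the front, and there are no other ends. For a string $E$ in the decomposition, let $\partial E \subset \leg$ be the pair of points over its ends. For a local system $E$, let $\partial E = \emptyset$.

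\begin{defn}
The \dfn{canonical ruling} of $\leg$ along $C$ is the partition of the points of $\leg$ over $C$ into the pairs $\partial E$.
\end{defn}

\begin{lem}
\label{lem:degree}
If $E$ is a string in $F|_C$ and $H^d(C;E) \neq 0$, then both points of $\partial E$ have Maslov potential $d$.
\end{lem}

\begin{proof}
Let $E$ have degree $j$. By Proposition~\ref{prop:triple}(3), a closed end of $E$ has potential $j$ and an open end has potential $j+1$. The cohomology of $E$ lies in degree $j$ if both ends are closed, lies in degree $j+1$ if both are open, and vanishes otherwise.
\end{proof}

Given two points $P,Q \in \leg$ that do not lie over $C$, we define the \dfn{linking number} $\lk_2(\partial E,\{P,Q\}) \in \ff$ to be the parity of the number of points of $\partial E$ on either arc of $\leg$ from $P$ to $Q$. It equals $1$ exactly when $\partial E$ is a pair that alternates with $\{P,Q\}$ around $\leg$.

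Let $W_-$ and $W_+$ be slight open enlargements of the two disks bounded by $C$. The next proposition is an analog of the identity $\chi(\rho_L) = \chi(L)$ from \cite{ccrsy}, which relates a filling $L$ to its canonical ruling $\rho_L$. The fact that our filling is a disk enters through the vanishing of $\Ext^1(F,F)$.

\begin{prop}
\label{prop:separate}
Let $E$ be a summand in the decomposition of $F|_C$, and let $e \in \End(F|_C)$ be the projection onto $E$. There are endomorphisms $g_\pm$ of $F|_{W_\pm}$ such that $g_- + g_+ = e$ over $C$. If $y_\pm \in \leg$ lie over the interiors of the corresponding disks bounded by $C$, then
\[ g_-(y_-) + g_+(y_+) = \lk_2(\partial E,\{y_-,y_+\}). \]
\end{prop}

\begin{proof}
We may take the annulus $A = W_- \cap W_+$ so thin that the front is a product in it. Then $F|_A$ is pulled back from $C$, so $e$ extends over $A$. The endomorphisms $g_\pm$ come from the Mayer--Vietoris sequence
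\[ \End(F|_{W_-}) \oplus \End(F|_{W_+}) \to \End(F|_A) \to \Ext^1(F,F) = 0. \]

Consider the $\ff$-valued function on $\leg$ that equals $g_-(y)$ over the first open disk and $g_+(y)$ over the second. It is locally constant away from the points over $C$. At such a point $y$, it jumps by $g_-(y)+g_+(y)$, which is the scalar by which $e$ acts on the one-dimensional microstalk of $F|_C$ at $y$. That microstalk belongs to the string that ends at $y$. Thus, the function jumps precisely at the points of $\partial E$, and the formula follows.
\end{proof}

\subsection{Radius and Width}
\label{ssec:width}

In this subsection the front need not be generic. Let $u$ be the nonzero element of $H^0(S^2;F)$, which we also view as a morphism $\ff_{S^2} \to F$. We say that $u$ is \dfn{supported} in a closed set $D$ if it restricts to zero in $H^0(S^2 \setminus D;F)$. Equivalently, $u$ factors through the restriction $\ff_{S^2} \to \ff_D$.

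\begin{defn}
The \dfn{radius} and \dfn{width} of $F$ at $x \in S^2$ are
\begin{align*}
r(x) &= \inf \{\rho \in [0,\pi] : u \text{ is supported in } D(x,\rho)\}, \\
w(x) &= r(x) + r(-x) - \pi.
\end{align*}
When $0<r(x)<\pi$, the \dfn{contact set} at $x$ is $T(x) = \leg \cap K(x,r(x))$.
\end{defn}

The width can have either sign.

\begin{ex}
\label{ex:ends}
The sheaf $\ff_{B(o,\pi/2)}[2]$ belongs to a standard triple with knot $R_{-\pi/2}(Y_o)$ and grading $-\pi/2$. Its class $u$ generates the compactly supported cohomology of an open disk, so it is supported at $o$. Hence $r(x) \leq \dist(x,o)$, and $w \leq 0$ everywhere.

Now take any standard triple with knot $R_{3\pi/2}(Y_o)$ and grading $3\pi/2$. The front is an embedded circle of potential $1$, so Proposition~\ref{prop:triple}(3) shows that the cohomology sheaves of $F$ in negative degrees are locally constant, and hence constant. They must vanish, as the lowest nonzero one would contribute to $H^*(S^2;F)$ in a negative degree. It follows that $u$ is a section of the cohomology sheaf in degree $0$, so it has a nonzero germ at some point $q$. Hence $r(x) \geq \dist(x,q)$, and $w \geq 0$ everywhere.
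\end{ex}

\begin{lem}
\label{lem:radius}
The radius has the following properties.
\begin{enumerate}
\item It is $1$-Lipschitz in $x$. It changes by at most $\delta$ under a contact isotopy whose trajectories project to paths of length at most $\delta$ in $S^2$.
\item If $0<r(x)<\pi$ and $|s|$ is small, then applying $R_s$ adds $s$ to $r(x)$.
\item If $0<r(x)<\pi$, then $T(x)$ is nonempty.
\item If $\leg$ is not a fiber and $w(x)=0$, then $0<r(x)<\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim in (1) is the triangle inequality. For the second, suppose that $u$ factors through $\ff_{D(x,\rho)}$. The distinguished class of $\mathcal{K}_1F$ is $\mathcal{K}_1u$, which then factors through $\mathcal{K}_1\ff_{D(x,\rho)}$. The extension of $\ff_{D(x,\rho)}$ to $S^2 \times [0,1]$ has microsupport in the zero section over the complement of $D(x,\rho+\delta)$, so it is locally constant there. It vanishes there at time $0$, and therefore also at time $1$. Thus, $\mathcal{K}_1u$ is supported in $D(x,\rho+\delta)$. Reversing the isotopy gives the opposite inequality.

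The same factorization argument, now using \eqref{eq:round}, proves (2).

If $T(x)$ were empty, then $\leg$ would miss $K(x,\rho)$ for all $\rho$ in an interval $[\rho_1,\rho_2]$ with $r(x)$ in its interior. By Morse theory, $u$ would be supported in $D(x,\rho_1)$ as well as in $D(x,\rho_2)$. This contradiction proves (3).

If (4) fails, then we may replace $x$ by $-x$ if necessary to get $r(x)=0$ and $r(-x)=\pi$. Since $\leg \neq Y_x$, some point of $Y_x$ is not in $\leg$. Let $\Delta' \subset \Delta$ be the sets given by propagation at $x$. The class $u$ is supported in arbitrarily small disks around $x$, so it vanishes on $\Delta'$ and hence on $\Delta$. Its germ at $x$ is therefore zero. But then $u$ vanishes on a neighborhood of $x$, which means that $r(-x)<\pi$.
\end{proof}

\subsection{The Linking Theorem}
\label{ssec:linking}

We say that $\leg$ is in \dfn{general position} with respect to $x$ if
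\begin{itemize}
\item its front is generic and misses $\pm x$, and
\item only finitely many points of $\leg$ lie on the knots $K(\pm x,\rho)$, and these give nondegenerate tangencies of the front with circles centered at $x$, located away from the cusps and double points and at distinct distances from $x$.
\end{itemize}
For a given $x$, general position can be achieved by an arbitrarily $C^\infty$-small contact isotopy.

Suppose that $\leg$ is in general position and that $0<r(\pm x)<\pi$. By Lemma~\ref{lem:radius}(3), the sets $T(x)$ and $T(-x)$ consist of single points $P$ and $Q$. They lie over points at distances $r(x)$ and $\pi-r(-x)$ from $x$. These distances are distinct, so $w(x) \neq 0$.

\begin{thm}
\label{thm:link}
In this situation, let $C = \partial D(x,\rho)$ be an admissible circle with $\rho$ strictly between $r(x)$ and $\pi-r(-x)$. An odd number of pairs in the canonical ruling along $C$ have linking number $1$ with $\{P,Q\}$. Both points of any such pair have Maslov potential
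\[ d = \begin{cases} 0 & \text{if } w(x)>0, \\ -1 & \text{if } w(x)<0. \end{cases} \]
\end{thm}

\begin{proof}
Let $f = \dist(x,\cdot)$. By general position, $G = Rf_*F$ is a constructible sheaf on $\rr$ with compact support, so it is a sum of shifted interval sheaves. Its total cohomology is spanned by $u$. Thus, all of the intervals but one are half-open, and the remaining summand $J$, which carries $u$, is either $\ff_{[\alpha,\beta]}$ or $\ff_{(\alpha,\beta)}[1]$.

Restricting the generator of $H^0(\rr;J)$ to open half-lines, we find that
\[ \bigl(r(x),\ \pi - r(-x)\bigr) = \begin{cases} (\beta,\alpha) & \text{if } J = \ff_{[\alpha,\beta]}, \\ (\alpha,\beta) & \text{if } J = \ff_{(\alpha,\beta)}[1]. \end{cases} \]
The first case occurs when $w(x)>0$ and the second when $w(x)<0$. In either case, $\alpha<\rho<\beta$, and the stalk $J_\rho$ is a one-dimensional summand of $H^d(C;F)$. Rename $P$ and $Q$ as $y_-$ and $y_+$, so that $y_-$ lies at level $\alpha$ and $y_+$ lies at level $\beta$.

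Fix an inclusion $i \colon J \to G$ and a projection $\sigma \colon G \to J$ with $\sigma i = \mathrm{id}$. For each summand $E$ of $F|_C$, with projection $e$, let $\lambda(E) \in \ff$ be the scalar
\[ J_\rho \xrightarrow{\ i\ } H^d(C;F) \xrightarrow{\ e\ } H^d(C;F) \xrightarrow{\ \sigma\ } J_\rho. \]
We claim that
\begin{equation}
\label{eq:lambda}
\lambda(E) = \lk_2(\partial E,\{P,Q\}).
\end{equation}

To see this, apply Proposition~\ref{prop:separate} with $W_- = \{f<\rho+\epsilon\}$ and $W_+ = \{f>\rho-\epsilon\}$. The composite $\sigma \circ Rf_*(g_-) \circ i$ is an endomorphism of the restriction of $J$ to $(-\infty,\rho+\epsilon)$. That restriction is a shifted interval sheaf, so the composite is multiplication by a scalar $\lambda_-$. We compute this scalar at $\alpha$. In the direction determined by $y_-$, the microstalk of $G$ at $\alpha$ is a microstalk of $F$ at $y_-$, since $y_-$ is the only tangency at that level. It is one-dimensional, and $J$ has a nonzero microstalk in the same direction. Hence $i$ and $\sigma$ induce inverse isomorphisms on these microstalks, and $\lambda_- = g_-(y_-)$. The same argument at $\beta$ shows that $g_+$ induces the scalar $\lambda_+ = g_+(y_+)$. Taking stalks at $\rho$ and using $e = g_- + g_+$, we obtain
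\[ \lambda(E) = \lambda_- + \lambda_+ = g_-(y_-)+g_+(y_+). \]
Proposition~\ref{prop:separate} now yields \eqref{eq:lambda}.

The projections $e$ add up to the identity, so $\sum_E \lambda(E) = 1$. This proves the first assertion. If $\lambda(E)=1$, then $E$ is a string by \eqref{eq:lambda}, and $H^d(C;E) \neq 0$ by the definition of $\lambda(E)$. The second assertion follows from Lemma~\ref{lem:degree}.
\end{proof}

When the width vanishes, a small perturbation can produce either case of the theorem. This gives the obstruction in the form that we will use, with no genericity hypothesis.

\begin{cor}
\label{cor:obstruct}
Suppose that $\leg$ is not a fiber and that $w(x)=0$. If $\gamma$ is positive on all of $T(x) \cup T(-x)$, or negative on all of it, then $\gamma$ has at least four zeros, counted with multiplicity.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:radius}(4), we have $0<r(\pm x)<\pi$, so the contact sets are defined. Suppose first that $\gamma$ is positive on them. Apply $R_{-s}$ for a small $s>0$, which changes the width at $x$ to $-2s$. Then apply a much smaller isotopy to achieve general position. Letting $s \to 0$, we obtain standard triples $(\leg_m,\gamma_m,F_m)$ in general position, each with negative width at $x$, such that $(\leg_m,\gamma_m)$ converges smoothly to $(\leg,\gamma)$.

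The radii at $\pm x$ converge by Lemma~\ref{lem:radius}(1), so the points $P_m$ and $Q_m$ accumulate only on $T(x) \cup T(-x)$. Hence $\gamma_m$ is positive at $P_m$ and $Q_m$ for large $m$. Theorem~\ref{thm:link} provides two points of potential $-1$ that alternate with $P_m$ and $Q_m$ around $\leg_m$, so $\gamma_m$ changes sign at least four times. By Rolle's theorem, the limit $\gamma$ has at least four zeros with multiplicity.

If $\gamma$ is negative on the contact sets, then we apply $R_s$ instead. The width becomes positive, and the theorem provides two points of potential $0$ that alternate with two points of negative grading.
\end{proof}

\section{Rigidity of Eversions}
\label{sec:eversion}

We now prove Theorem~\ref{thm:eversion}. The width changes sign during the isotopy, so it must vanish somewhere. If the theorem were false, then Corollary~\ref{cor:obstruct} would force $\gamma$ to have opposite signs on $T(x)$ and $T(-x)$ wherever this happens. We could then make a continuous choice between $x$ and $-x$ along the zero set of the width, and we will see that no such choice exists.

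Fix a great circle $\Sigma \subset S^2$. A subset of $\leg$ is \dfn{degenerate} if it contains two distinct points or a zero of $\gamma$.

\begin{lem}
\label{lem:generic}
After an arbitrarily $C^\infty$-small perturbation that fixes its endpoints, a graded Legendrian isotopy $\leg_t$ satisfies the following for all $0<t<1$:
\begin{enumerate}
\item The knot $\leg_t$ is not a fiber.
\item There are no $x \in \Sigma$ and $\rho \in (0,\pi)$ for which $\leg_t \cap K(x,\rho)$ and $\leg_t \cap K(-x,\pi-\rho)$ are both degenerate.
\end{enumerate}
\end{lem}

\begin{proof}
In suitable Darboux coordinates, a Legendrian arc is the $1$-jet of an arbitrary function. We may therefore vary the positions and the Legendrian tangent directions of $\leg_t$ independently at any finite set of distinct points. By multijet transversality, it suffices to check that each forbidden configuration imposes more equations than it has unknowns.

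For (1), requiring four distinct points of $\leg_t$ to lie over a single point of $S^2$ imposes six equations on five unknowns.

For (2), we begin with the three unknowns $(t,x,\rho)$. Requiring two points of $\leg_t$ to lie on a given curve in $Y$ adds two unknowns and four equations. Requiring one point to lie on that curve and be a zero of $\gamma_t$ adds one unknown and three equations. Each degenerate intersection thus lowers the dimension by two. The curves $K(x,\rho)$ and $K(-x,\pi-\rho)$ are disjoint, so the two conditions involve distinct points of $\leg_t$. The expected dimension is $3-2-2=-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eversion}]
Suppose that every $\gamma_t$ has at most three zeros with multiplicity. By Lemma~\ref{lem:standard}(2), we may prolong the isotopy, without creating zeros, so that it begins at $(R_{-\pi/2}(Y_o),-\pi/2)$ and ends at $(R_{3\pi/2}(Y_o),3\pi/2)$. Reparametrize it by $[0,1]$. Having at most three zeros with multiplicity is a $C^3$-open condition, so we may also assume the conclusions of Lemma~\ref{lem:generic}.

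Extend $\leg_t$ to a contact isotopy, and let $F_t = \mathcal{K}_t(\ff_{B(o,\pi/2)}[2])$. Write $r_t$, $w_t$, and $T_t$ for the radius, width, and contact sets of $F_t$. By Lemma~\ref{lem:radius}(1), the functions $r$ and $w$ are continuous on the annulus $\Sigma \times [0,1]$. By Example~\ref{ex:ends}, we have $w_0 \leq 0$ and $w_1 \geq 0$. Thus,
\[ Z = \{(x,t) \in \Sigma \times [0,1] : w_t(x) = 0\} \]
is compact, nonempty, and invariant under the involution $(x,t) \mapsto (-x,t)$.

For $(x,t) \in Z$, the contact set $T_t(x)$ is defined and nonempty by Lemma~\ref{lem:radius}. Call $(x,t)$ \emph{positive} if $\gamma_t>0$ on $T_t(x)$ and \emph{negative} if $\gamma_t<0$ on $T_t(x)$. These conditions are mutually exclusive. They are also open in $Z$, by the continuity of $r$ and the compactness of the knots.

At least one of $(x,t)$ and $(-x,t)$ is positive or negative. This is clear for $t=0$ and $t=1$. For other $t$, it follows from Lemma~\ref{lem:generic}(2), since $r_t(-x) = \pi - r_t(x)$ on $Z$. On the other hand, Corollary~\ref{cor:obstruct} shows that $(x,t)$ and $(-x,t)$ cannot both be positive and cannot both be negative. It follows that $Z$ is the disjoint union of the relatively open sets
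\begin{align*}
Z_+ &= \{(x,t) \in Z : (x,t) \text{ is positive or } (-x,t) \text{ is negative}\}, \\
Z_- &= \{(x,t) \in Z : (x,t) \text{ is negative or } (-x,t) \text{ is positive}\}.
\end{align*}
Both sets are compact, and the involution exchanges them. Hence the function $h = \dist(\cdot,Z_-) - \dist(\cdot,Z_+)$ on the annulus is odd under the involution and has no zeros on $Z$.

The complex-valued function $w+ih$ therefore never vanishes, and the involution carries it to its conjugate. Parametrize $\Sigma$ by an angle $\phi$, and lift the argument of $w+ih$ to a continuous function $\psi \colon \rr \times [0,1] \to \rr$. The sum
\[ \psi(\phi,t) + \psi(\phi+\pi,t) \]
takes values in $2\pi\zz$, so it is constant. Since $w_1 \geq 0$, the function $\psi(\cdot,1)$ takes values in a single interval $[-\frac{\pi}{2},\frac{\pi}{2}] + 2\pi m$, so the constant is $4\pi m$. Since $w_0 \leq 0$, the function $\psi(\cdot,0)$ takes values in a single interval $[\frac{\pi}{2},\frac{3\pi}{2}] + 2\pi m'$, so the constant is $2\pi + 4\pi m'$. This is impossible for integers $m$ and $m'$.
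\end{proof}

\section{Caustics and Vertices}
\label{sec:caustics}

It remains to pass from the zeros of the grading at a single time to the critical points of the conjugate time $t_k$. If $t_k$ is a Morse function, this is immediate. The following proposition deals with degenerate critical points as well.

\begin{prop}
\label{prop:graph}
Let $(\leg_t,\gamma_t)$ be an isotopy of standard graded Legendrian knots, parametrized by $(\theta,t) \in S^1 \times [0,1]$. Suppose that the zero set of $\gamma$ is the graph of a smooth function $\tau \colon S^1 \to (0,1)$ and that $\partial_t\gamma>0$ along this graph. If $\tau$ has finitely many critical points, then it has at least two local minima and two local maxima.
\end{prop}

\begin{proof}
Note that $\gamma_0<0$ and $\gamma_1>0$. Suppose that $\tau$ has only one local minimum, or equivalently only one local maximum. If $\tau$ is Morse, then each $\gamma_t$ has no zeros, one double zero, or two simple zeros, which contradicts Theorem~\ref{thm:eversion}. We reduce to this case by perturbing the isotopy near each critical point $\theta_0$ of $\tau$.

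Choose local coordinates $(z_1,z_2)$ on $S^2$ in which the nearby contact elements have the form $dz_2 = m\,dz_1$, so that $(z_1,z_2,m)$ are local coordinates on $Y$. At $(\theta_0,\tau(\theta_0))$ the knot is tangent to the fiber, so $(m,t)$ are local coordinates on the parameter annulus. In terms of the function $S(m,t) = z_2 - mz_1$, the knots are given by
\[ z_1 = -S_m, \qquad z_2 = S - mS_m. \]
Conversely, any small compactly supported change in $S$ defines a new Legendrian isotopy.

The zero set of $\gamma$ is locally $\{S_{mm}=0\}$. Since $\tau'(\theta_0)=0$, the function $m$ restricts to a local coordinate on this curve, and we regard $\tau$ as a function of $m$ with critical point $m_0$. The hypothesis $\partial_t\gamma>0$ implies that
\[ S_{mm} = U(m,t)\,(t-\tau(m)) \]
for a nonvanishing function $U$.

Let $\ell(m) = (m-m_0)^2$ if $m_0$ is the minimum, and let $\ell(m) = -(m-m_0)^2$ if it is the maximum. Otherwise, $\tau$ is monotone near $m_0$, and we let $\ell(m) = \pm(m-m_0)$ be monotone in the same direction. Choose a function $V$ with $V_{mm} = U\ell$ and a cutoff function $\chi$ that equals $1$ near $(m_0,\tau(m_0))$. Replace $S$ by $S - \epsilon\chi V$ for a small $\epsilon>0$.

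On a fixed neighborhood of the point, the new zero set is the graph of $\tau + \epsilon\ell$. Away from $m_0$, the derivatives $\tau'$ and $\ell'$ have the same sign. Hence $\tau+\epsilon\ell$ has a single nondegenerate critical point in the neighborhood if $m_0$ is an extremum, and it has none otherwise. Outside these neighborhoods, $\tau'$ is bounded away from zero, so no new critical points appear when $\epsilon$ is small. The perturbed isotopy therefore has a Morse function $\tau$ with exactly two critical points, as desired.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:caustic}]
Identify the unit cotangent bundle of the given metric with $Y$ by matching $(q,\nu)$ with the ray of the covector $\langle\nu,\cdot\rangle$. The geodesic flow is generated by the dual norm $N(q,\xi)$, which is positively homogeneous in $\xi$, so it is a contact isotopy. Let $(\leg_t,\gamma_t)$ be the image of $(Y_p,0)$ under this flow. These knots are standard, and their fronts are $q(\theta,t) = \exp_p(t\theta)$. In particular, a time $t>0$ is conjugate along the geodesic $\theta$ if and only if $\gamma_t(\theta) \in \pi\zz$.

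We claim that $\partial_t\gamma>0$ whenever $\gamma \in \pi\zz$. In the notation of Section~\ref{ssec:graded}, we have $a=0$ and $\partial_t\gamma = (\partial_t a)/b$ at such a point. Differentiating Hamilton's equation $\partial_t q = N_\xi$ with respect to $\theta$ shows that $\partial_t a$ is a positive multiple of $b\,N_{\xi\xi}(n,n)$. Strong convexity gives $N_{\xi\xi}(n,n)>0$, which proves the claim.

Consequently, $\gamma_t(\theta)$ crosses each multiple of $\pi$ at most once, and it crosses $k\pi$ at the time $t_k(\theta)$. The function $t_k$ is smooth by the implicit function theorem. The knots $(\leg_t,\gamma_t-k\pi)$ are standard by Lemma~\ref{lem:standard}(1). The theorem follows by applying Proposition~\ref{prop:graph} to them on a time interval $[0,t_*]$ with $t_*>\max t_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:focal}]
The lift of a cooriented simple closed curve has a grading with values in $(0,\pi)$. This graded knot is standard, since the curve is isotopic through embedded curves to a round circle. The proof of Theorem~\ref{thm:caustic} now applies with this knot in place of $Y_p$, which gives (1).

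For (2), use the given isotopy to make the lift a standard graded knot $(\leg,\gamma)$. The geodesic curvature of the curve is $\pm\cot\gamma$, so its vertices are the critical points of $\gamma$. The grading of $R_s(\leg)$ is $\gamma+s$, which vanishes along the graph $s=-\gamma(\theta)$. Apply Proposition~\ref{prop:graph} to this isotopy over a sufficiently long interval of $s$.
\end{proof}

\begin{rem}
By passing to the double cover, we see that Theorem~\ref{thm:caustic} also holds on the projective plane. Our method gives only lower bounds, so it does not decide whether the higher caustics on an ellipsoid have \emph{exactly} four cusps.
\end{rem}

\begin{thebibliography}{99}

\bibitem{arnold:book}
V.~I. Arnold, \emph{Topological invariants of plane curves and caustics}, University Lecture Series, vol.~5, American Mathematical Society, 1994.

\bibitem{arnold:caustiques}
V.~I. Arnold, \emph{Sur les propri\'et\'es topologiques des projections lagrangiennes en g\'eom\'etrie symplectique des caustiques}, Rev. Mat. Univ. Complut. Madrid \textbf{8} (1995), 109--119.

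\bibitem{arnold:waves}
V.~I. Arnold, \emph{Topological problems of the theory of wave propagation}, Russian Math. Surveys \textbf{51} (1996), no.~1, 1--47.

\bibitem{atiponrat}
W.~Atiponrat, \emph{An obstruction to decomposable exact Lagrangian fillings}, arXiv:1512.08056.

\bibitem{blaschke}
W.~Blaschke, \emph{Vorlesungen \"uber Differentialgeometrie I}, Springer, Berlin, 1930.

\bibitem{bt}
G.~Bor and S.~Tabachnikov, \emph{On cusps of caustics by reflection: billiard variations on the four vertex theorem and on Jacobi's last geometric statement}, Amer. Math. Monthly \textbf{130} (2023), 454--467.

\bibitem{cp}
Yu.~V. Chekanov and P.~E. Pushkar, \emph{Combinatorics of fronts of Legendrian links and the Arnol'd 4-conjectures}, Russian Math. Surveys \textbf{60} (2005), no.~1, 95--149.

\bibitem{ccrsy}
L.~Chen, G.~Crider-Phillips, B.~Reinoso, J.~Sabloff, and L.~Yao, \emph{Non-orientable Lagrangian fillings of Legendrian knots}, arXiv:2203.16605.

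\bibitem{g:cusps}
S.~Guillermou, \emph{The three cusps conjecture}, arXiv:1603.07876.

\bibitem{g:book}
S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque \textbf{440} (2023).

\bibitem{gks}
S.~Guillermou, M.~Kashiwara, and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. \textbf{161} (2012), 201--245.

\bibitem{ik}
J.~Itoh and K.~Kiyohara, \emph{The cut loci and the conjugate loci on ellipsoids}, Manuscripta Math. \textbf{114} (2004), 247--264.

\bibitem{jacobi}
C.~G.~J. Jacobi, \emph{Vorlesungen \"uber Dynamik}, Reimer, Berlin, 1866.

\bibitem{ks}
M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren der Mathematischen Wissenschaften, vol.~292, Springer, 1990.

\bibitem{stz}
V.~Shende, D.~Treumann, and E.~Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. \textbf{207} (2017), 1031--1133.

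\bibitem{viterbo}
C.~Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. \textbf{292} (1992), 685--710.

\bibitem{waters}
T.~Waters, \emph{The conjugate locus on convex surfaces}, Geom. Dedicata \textbf{200} (2019), 241--254.

\end{thebibliography}

\end{document}
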